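\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\ds}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\diver}{div}

\title[Geometric control in periodic homogenization]{Geometric control and quantum ergodicity in periodic homogenization}
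\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Dirichlet wave equations in a bounded $C^{1,1}$ domain, with bounded measurable density and conductivity of period $\eps$. We prove that the geometric control condition for the homogenized equation implies interior observability in the same time, uniformly in $\eps$, for all data with eigenvalues at most $\delta\eps^{-2}$. The order $\eps^{-2}$ is optimal. We also prove quantum ergodicity in this range when the homogenized billiard is ergodic. Both results come from one property of narrow spectral clusters: their energy travels along the generalized billiard rays of the homogenized medium.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the propagation of short waves governed by
\begin{equation}\label{wave}
\begin{cases}
\varrho(x/\eps)\partial_t^2u-\diver\big(A(x/\eps)\nabla u\big)=0&\text{in }\Om\times(0,T),\\
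u=0&\text{on }\partial\Om\times(0,T),\\
u(\cdot,0)=u_0,\quad \partial_tu(\cdot,0)=u_1&\text{in }\Om,
\end{cases}
\end{equation}
where $\Om\subset\R^d$, $d\ge2$, is a bounded connected $C^{1,1}$ domain. The density $\varrho$ and the real symmetric matrix $A$ are measurable, periodic with respect to a lattice $\Gamma$, and satisfy
\begin{equation}\label{ell}
\Lambda^{-1}\le\varrho\le\Lambda,\qquad \Lambda^{-1}I\le A\le\Lambda I .
\end{equation}
No smoothness is required, so composites with arbitrary interfaces are included. After dividing by a constant and changing variables linearly, we may and do assume that $\varrho$ has mean one and that the homogenized matrix of $A$ is $I$. The homogenized equation is then $\partial_t^2u-\Delta u=0$.

Write $A^\eps=A(\cdot/\eps)$ and $\varrho^\eps=\varrho(\cdot/\eps)$. Let $\La_\eps=-(\varrho^\eps)^{-1}\diver(A^\eps\nabla)$ be the Dirichlet operator on $L^2(\Om;\varrho^\eps dx)$, and let $(\lambda_{\eps,k},\psi_{\eps,k})_{k\ge1}$ be any orthonormal basis of eigenpairs. Set
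\[
\mathcal A_\eps^N=\operatorname{span}\{\psi_{\eps,k}:\lambda_{\eps,k}\le N\},\qquad
\mathcal E_\eps=\frac12\int_\Om\big(A^\eps\nabla u_0\cdot\overline{\nabla u_0}+\varrho^\eps|u_1|^2\big)dx .
\]

Let $\nu$ be the outer unit normal. A \emph{ray} is a Lipschitz curve $\gamma:[0,T]\to\overline\Om$ such that
\begin{equation}\label{ray}
|\dot\gamma|=1\ \text{ a.e.},\qquad \ddot\gamma=-\nu(\gamma)\,\alpha\ \text{ in }\mathcal D'(0,T),
\end{equation}
for a nonnegative measure $\alpha$ carried by $\{t:\gamma(t)\in\partial\Om\}$. We denote the set of rays by $\cR_T$. If $\partial\Om$ is smooth, every ray is a generalized geodesic in the sense of Melrose and Sj\"ostrand (Lemma~\ref{l.MS}). For an open set $\omega\subset\R^d$, the \emph{geometric control condition} reads
\begin{equation}\label{GCC}\tag{G}
\text{every }\gamma\in\cR_T\text{ meets }\omega .
\end{equation}
For smooth domains and fixed smooth coefficients, Bardos, Lebeau and Rauch \cite{BLR} showed that geometric control implies observability from $\omega$ in time $T$. The question we address is whether their theorem holds uniformly in $\eps$ for all waves that are long compared with the period.

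\begin{theorem}\label{t.main}
Assume \eqref{ell} and \eqref{GCC}. There are $\delta,C>0$, depending only on $A,\varrho,\Om,\omega,T$, such that the following holds for every $\eps>0$. If $N\le\delta\eps^{-2}$ and $u_0,u_1\in\mathcal A_\eps^N$, then the solution of \eqref{wave} satisfies
\begin{equation}\label{obs}
\mathcal E_\eps\le C\int_0^T\!\!\int_{\omega\cap\Om}|\partial_tu|^2\,\varrho^\eps\,dx\,dt .
\end{equation}
\end{theorem}

Lebeau \cite{Lebeau} proved an interior estimate in this range when a smooth density oscillates and the elliptic part does not. When $A$ oscillates, the results known to us in dimension $d\ge2$ concern observation on the boundary over a large time, with Lipschitz $A$ and with $N$ of order $\eps^{-1/2}$ \cite{LS}, $\eps^{-1}$ \cite{GWW} and $\eps^{-4/3}$ \cite{HZ}. Theorem~\ref{t.main} allows every region and every time given by geometric control. Neither \eqref{GCC} nor the order $\eps^{-2}$ can be essentially relaxed (Remark~\ref{r.sharp}). Our $\delta$ comes from compactness and is not explicit.

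The same analysis gives information on individual eigenfunctions. We call the billiard in $\Om$ \emph{ergodic} if almost every orbit exists for all time, with transversal reflections at a discrete set of times, and the resulting flow on $\Om\times S^{d-1}$ is ergodic for the Liouville measure. The Bunimovich stadium is an example.

\begin{theorem}\label{t.QE}
Assume \eqref{ell} and that the billiard in $\Om$ is ergodic. For every $a\in C(\overline\Om)$ and $\sigma>0$ there is $\delta>0$ such that, whenever $\delta^{-1}\le N\le\delta\eps^{-2}$,
\[
\frac1{\dim\mathcal A_\eps^N}\sum_{\lambda_{\eps,k}\le N}
\Big|\int_\Om a\,|\psi_{\eps,k}|^2\varrho^\eps dx-\fint_\Om a\,dx\Big|\le\sigma .
\]
\end{theorem}

Both theorems rest on a description of narrow spectral clusters. Let $P_\eps=\La_\eps^{1/2}$ and
\[
X^\eps_{s,r}=\operatorname{Ran}\one_{[s-r,s+r]}(P_\eps).
\]

\begin{theorem}\label{t.cluster}
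Assume \eqref{ell} and fix $r,T>0$. Suppose that $s_n\to\infty$ and $\eps_ns_n\to0$. Let $z_n\in X^{\eps_n}_{s_n,r}$ be unit vectors, and let $u_n(t)=e^{-itP_{\eps_n}}z_n$, extended by zero outside $\Om$. Then there is a probability measure $\Pi$ on $\cR_T$ such that, along a subsequence,
\[
\int_0^T\!\!\int_\Om\varphi(t,x)\,u_n\Big(t,x+\frac w{s_n}\Big)\overline{u_n(t,x)}\,\varrho^{\eps_n}dx\,dt
\longrightarrow\int_{\cR_T}\int_0^T\varphi(t,\gamma(t))\,e^{iw\cdot\dot\gamma(t)}\,dt\,d\Pi(\gamma)
\]
for all $\varphi\in C([0,T]\times\overline\Om)$ and $w\in\R^d$.
\end{theorem}

No rate is imposed on $\eps_ns_n\to0$. This is what produces the range $\delta\eps^{-2}$.

\subsection*{Techniques in the proofs}

\subsubsection*{Narrow clusters and thin layers}
We take our strategy from Huang and Zhuge \cite{HZ}. Following Miller \cite{Miller}, they reduce a wave estimate to clusters of bounded width. They then control a cluster at the boundary by comparing it, in a thin layer, with a solution of the homogenized equation whose normal derivative is governed by a Rellich identity. We use both steps. In the first, letting the width be large preserves the sharp time. In the second, we resolve the normal derivative in tangential frequency, which yields the law of reflection.

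\subsubsection*{An exact conservation law}
The comparison in \cite{HZ} is built on a second-order expansion in all of $\Om$, whose remainder $\eps^2\lambda^{3/2}$ limits it to $\lambda\lesssim\eps^{-4/3}$. We make no global comparison. Since translations by $\eps\Gamma$ preserve the equation, the correlation of a wave with its translate satisfies a conservation law with no homogenization error (Lemma~\ref{l.cons}). Correctors are used only to identify its terms, and there a relative error $O(\eps s)$ is harmless.

\subsubsection*{The boundary layer}
The boundary term of this law lives in a layer one wavelength thick. To compute it, we must exclude profiles that grow exponentially away from the boundary. Such profiles are genuine local solutions, so local homogenization cannot rule them out. We do so by a slab estimate (Theorem~\ref{t.slab}), based on the convexity of the first Bloch eigenvalue.

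\subsection*{Literature}
Uniform control in homogenization goes back to Lions \cite{Lions}. Avellaneda, Bardos and Rauch \cite{ABR} showed that it fails without a frequency cutoff, and Castro \cite{Castro} obtained the range $\delta\eps^{-2}$ in one dimension. Semiclassical measures and their use for Bloch waves are due to G\'erard \cite{Gerard}; see also \cite{LP}. For fixed coefficients, their boundary behavior was described by G\'erard and Leichtnam \cite{GL} and by Burq and G\'erard \cite{BG}. Passing from a transport equation with a boundary measure to generalized rays is the approach of Burq, Dehman and Le Rousseau \cite{BDL}. Our version uses the elastic bounce formulation \eqref{ray}, see \cite{Schatzman}, and the method of proof of the superposition principle \cite[\S8.2]{AGS}. For fixed operators, Shnirelman's theorem was extended to billiards in \cite{GL,ZZ}, and our proof of Theorem~\ref{t.QE} follows the averaging argument of \cite{GL}.

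\subsection*{Notation}
Constants are independent of $\eps$ and of the frequency. We write $\la\tau\ra=(1+\tau^2)^{1/2}$. The signed distance to $\partial\Om$, positive inside, is $\ds$, and $\Om_t=\{0<\ds<t\}$. We extend $\nu$ to a Lipschitz field on $\R^d$ with $|\nu|<1$ off $\partial\Om$.

\subsection*{Outline of the paper}
Section~\ref{s.red} deduces Theorem~\ref{t.main} from Theorem~\ref{t.cluster}. Section~\ref{s.transport} proves Theorems~\ref{t.cluster} and~\ref{t.QE}, using the slab estimate established in Section~\ref{s.slab}. The facts needed about rays are proved in the appendix.

\section{Reduction to narrow clusters}\label{s.red}

\subsection{Spectral localization}
Let $D$ be a self-adjoint operator, let $H$ be a bounded operator, and put
\[
\cO_T(x)=\int_0^T\|He^{-itD}x\|^2dt .
\]
Fix a real even $\beta\in C_c^\infty(-1,1)$ with $\|\beta\|_{L^2}=1$. For $r>0$ and $s\in\R$, set $x_s=r^{-1/2}\beta((D-s)/r)x$. The next lemma is a variant of the Plancherel argument in \cite[\S2]{HZ}.

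\begin{lemma}\label{l.loc}
We have $\int_\R\|x_s\|^2ds=\|x\|^2$ and
\[
\Big|\int_\R\cO_T(x_s)\,ds-\cO_T(x)\Big|\le Cr^{-1}\|H\|^2\|x\|^2 .
\]
\end{lemma}

\begin{proof}
The identity follows from the spectral theorem. With the unitary Fourier transform,
\[
x_s=(2\pi)^{-1/2}\int_\R r^{1/2}\hat\beta(r\tau)e^{is\tau}e^{-i\tau D}x\,d\tau .
\]
Plancherel's theorem in $s$ gives
\[
\int_\R\cO_T(x_s)\,ds=\int_\R r|\hat\beta(r\tau)|^2\,\cO_T(e^{-i\tau D}x)\,d\tau .
\]
Now use $|\cO_T(e^{-i\tau D}x)-\cO_T(x)|\le2|\tau|\|H\|^2\|x\|^2$ and $\|\hat\beta\|_{L^2}=1$.
\end{proof}

\subsection{Proof of Theorem \ref{t.main}}
We assume Theorem~\ref{t.cluster}. Take $D=D_\eps=\operatorname{diag}(P_\eps,-P_\eps)$ and $H(x_+,x_-)=\one_\omega(x_++x_-)$, so that $\|H\|^2\le2$. For $x_\pm=\frac12(u_1\mp iP_\eps u_0)$ we have $\|x\|^2=\mathcal E_\eps$, and $\cO_T(x)$ is the integral in \eqref{obs}. The subscript $\eps=0$ will refer to the Dirichlet Laplacian.

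\emph{Step 1: clusters.} The time spent by a ray in $\omega$ is a lower semicontinuous function on $\cR_T$. It is positive by \eqref{GCC}, and $\cR_T$ is compact by Lemma~\ref{l.compact}. So it is bounded below by some $c_0\in(0,T]$. Taking $w=0$ in Theorem~\ref{t.cluster} and arguing by contradiction, we find for each $r$ numbers $s_0>r$ and $\delta_0>0$ such that
\begin{equation}\label{S}
\int_0^T\|\one_\omega e^{\mp itP_\eps}z\|^2dt\ge\frac{c_0}2\|z\|^2
\qquad\text{for }z\in X^\eps_{s,r},\quad s_0\le s\le\delta_0/\eps .
\end{equation}
The two signs are related by complex conjugation.

\emph{Step 2: summation.} Fix $r$ so large that the error in Lemma~\ref{l.loc} is at most $\frac{c_0}4\|x\|^2$. Let $x$ have spectrum in $|D_\eps|\le\delta_0/(2\eps)$, with $\eps\le\delta_0/(2r)$. Then $x_s=0$ for $|s|>\delta_0/\eps$. For $|s|\ge s_0$ only one component of $x_s$ is nonzero, so \eqref{S} applies. With $s_1=s_0+r$ we obtain
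\begin{equation}\label{W}
\frac{c_0}4\|x\|^2\le\cO_T(x)+\frac{c_0}2\|\one_{[-s_1,s_1]}(D_\eps)x\|^2 .
\end{equation}
In the special case $A=I$, $\varrho=1$, the parameter $\eps$ is arbitrary. By density, \eqref{W} therefore holds for $D_0$ and all $x$, possibly with another $s_1$.

\emph{Step 3: uniqueness for the limit equation.} We use the argument of \cite{BLR}. Let $\mathcal N_{T'}=\{x:\cO_{T'}(x)=0\}$ for $D_0$. Since $\cO_T(x)\le\cO_{T'}(x)+2(T-T')\|x\|^2$, estimate \eqref{W} shows that $\mathcal N_{T'}$ is finite dimensional for $T-c_0/16\le T'\le T$. These spaces decrease with $T'$, so they are constant on some interval $[T_1,T_2]$ with $T_1<T_2\le T$. Hence $\mathcal N_{T_2}$ is invariant under $e^{-itD_0}$ for $0\le t\le T_2-T_1$. If it were nonzero, it would contain an eigenvector of $D_0$. This would give an eigenfunction of the Laplacian vanishing on $\omega\cap\Om$, contrary to analyticity. Thus $\mathcal N_T=\{0\}$.

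\emph{Step 4: compactness.} Suppose the theorem fails. Then there are unit vectors $x_n$ with spectrum in $|D_{\eps_n}|\le o(1)/\eps_n$ and with $\cO_T(x_n)\to0$. Since $P_\eps\ge c>0$, we have $\eps_n\to0$. We may assume $\varrho^{\eps_n}x_n\rightharpoonup x$ in $L^2$.

The classical homogenization theorem \cite[Ch.~2]{Shen} says that $\varrho^{\eps_n}y_n\rightharpoonup y$ implies $\La_{\eps_n}^{-1}y_n\to\La_0^{-1}y$ in $L^2$. Iterating and using polynomial approximation, we get
\begin{equation}\label{conv}
F(P_{\eps_n})y_n\to F(P_0)y\quad\text{in }L^2,\qquad F\in C_c([0,\infty)).
\end{equation}
Together with \eqref{W}, this gives $x\ne0$. If $\phi$ is an eigenfunction of $P_0$ and $F=1$ at its frequency, then $F(P_{\eps_n})\phi\to\phi$. Testing against such $\phi$ and using \eqref{conv} shows that $\varrho^{\eps_n}e^{-itD_{\eps_n}}x_n\rightharpoonup e^{-itD_0}x$ for each $t$. Therefore $x\in\mathcal N_T$, which contradicts Step 3. \qed

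\begin{remark}\label{r.sharp}
By \eqref{conv}, the conclusion of Theorem~\ref{t.main} implies observability of the homogenized equation in time $T$. In a smooth domain, this forces every transversally reflected ray of length $T$ to meet $\overline\omega$; see \cite{BLR}.

The order $\eps^{-2}$ is optimal because of the familiar standing waves at a band edge. Take $A=I$ and $\varrho=1+c\cos2\pi y_1$ with $c\neq0$ small. The problem $-\psi''=E\varrho\psi$ has a simple antiperiodic eigenvalue $E$, with real eigenfunction $\psi$. Since $\int_0^1\psi\psi'=0$, there is an antiperiodic solution of $-\psi_1''-E\varrho\psi_1=2\psi'$. For $0\neq\varphi\in C_c^\infty(\Om\setminus\overline\omega)$, put
\[
v=\varphi\,\psi(x_1/\eps)+\eps\,\partial_1\varphi\,\psi_1(x_1/\eps),\qquad s=\sqrt E/\eps .
\]
Then $\|(\La_\eps-s^2)v\|\le C$, so $\|(P_\eps-s)v\|\le C\eps$. The wave $e^{-itP_\eps}\one_{[0,2s]}(P_\eps)v$ differs from $e^{-its}v$ by $O(\eps)$ on $[0,T]$. It violates \eqref{obs} with $N=4E\eps^{-2}$.
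\end{remark}

\section{Transport of clusters along rays}\label{s.transport}

Let $\eps_n,s_n,u_n$ be as in Theorem~\ref{t.cluster}. We drop the index $n$ and write
\[
h=1/s,\qquad\eta=\eps/h,\qquad f=(h^2\La_\eps-1)u,\qquad e=|u|^2+h^2|\nabla u|^2 .
\]
Both $h$ and $\eta$ tend to zero. Since $u(t)$ is a unit vector in $X^\eps_{s,r}$,
\begin{equation}\label{basic}
\|f\|_{L^2}\le Ch,\qquad\int_\Om e\,dx\le C .
\end{equation}
Constants may depend on $r$. For arbitrary times $t_n$, the vectors $u_n(t_n)$ again satisfy the hypotheses of the theorem. All asymptotic statements below are therefore uniform in $t$.

\subsection{Corrector estimates}

\begin{lemma}\label{l.corr}
Let $O\subset\R^d$ be open, $v\in H^1(O)$ and $-\diver(A^\eps\nabla v)=F\in L^2(O)$. For $\phi\in H_0^1(O)$ and $\psi\in W^{1,1}(\R^d)$,
\[
\Big|\int\phi\,(A^\eps-I)\nabla v\Big|\le C\eps\int\big(|\nabla v||\nabla\phi|+|F||\phi|\big),\qquad
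\Big|\int(\varrho^\eps-1)\psi\Big|\le C\eps\int|\nabla\psi| .
\]
\end{lemma}

\begin{proof}
The periodic correctors $\chi_i$, which solve $\diver A(e_i+\nabla\chi_i)=0$, are H\"older continuous by the De Giorgi--Nash theorem. By \cite[Proposition 3.1.1]{Shen} there are then bounded periodic $H^1$ functions $\Sigma_{kji}=-\Sigma_{jki}$ with $(A(e_i+\nabla\chi_i))_j-\delta_{ij}=\partial_k\Sigma_{kji}$. Repeated indices are summed. By symmetry of $A$,
\[
\big((A^\eps-I)\nabla v\big)_i=\eps\,\partial_k(\Sigma_{kji}^\eps)\,\partial_jv-\eps\nabla(\chi_i^\eps)\cdot A^\eps\nabla v .
\]
Multiply by $\phi\in C_c^\infty(O)$ and integrate. The antisymmetry of $\Sigma$ and the equation for $v$ turn the right side into
\[
-\eps\int\Sigma^\eps_{kji}\,\partial_k\phi\,\partial_jv+\eps\int\chi_i^\eps\big(A^\eps\nabla v\cdot\nabla\phi-F\phi\big).
\]
The first estimate follows by density. For the second, write $\varrho-1$ as the divergence of a bounded periodic field.
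\end{proof}

We apply the lemma to the equation $-h^2\diver(A^\eps\nabla u)=\varrho^\eps(u+f)$. It shows that $u$ is a weak approximate solution of the homogenized Helmholtz equation:
\begin{equation}\label{helm}
\Big|\int u\,(h^2\Delta+1)\phi\Big|\le C\int\big(\eta\, e^{1/2}+|f|\big)\sum_{j=0}^2|h^j\nabla^j\phi|,\qquad\phi\in H_0^2(\Om).
\end{equation}

\subsection{The conservation law}
Fix $W\ge1$ and a smooth $\theta$ with $\theta=0$ on $(-\infty,W+1]$ and $\theta=1$ on $[W+2,\infty)$. Put $\theta_h=\theta(\ds/h)$ and $u^w=u(\cdot+hw)$. For $w\in\eta\Gamma$ with $|w|\le W$ and a Lipschitz function $\varphi$, define
\[
J^w=hA^\eps\big(\bar u\nabla u^w-u^w\nabla\bar u\big),\qquad\cB(\varphi,w)=\int\varphi\,\nabla\theta_h\cdot J^w\,dx .
\]

\begin{lemma}\label{l.cons}
We have
\begin{equation}\label{cons}
2i\frac d{dt}\int\varphi\,\theta_h\,u^w\bar u\,\varrho^\eps dx=\int\theta_h\nabla\varphi\cdot J^w\,dx+\cB(\varphi,w)+O(h).
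\end{equation}
In particular $|\cB(\varphi,w)|\le C$, where $C$ depends on the Lipschitz norm of $\varphi$.
\end{lemma}

\begin{proof}
Since $hw\in\eps\Gamma$, the coefficients are invariant under translation by $hw$. On $\Om\cap(\Om-hw)$, which contains the support of $\theta_h$, the symmetry of $A$ therefore gives
\[
\diver J^w=h\varrho^\eps\big(u^w\,\overline{\La_\eps u}-\bar u\,(\La_\eps u)^w\big).
\]
Now $h\La_\eps u=2i\partial_tu-su+h(P_\eps-s)^2u$. The terms containing $su$ cancel, and so $\diver J^w=-2i\varrho^\eps\partial_t(u^w\bar u)+O(h)$ in $L^1$. Testing with $\varphi\theta_h$ proves \eqref{cons}. The last assertion follows from \eqref{basic} and $\|\partial_t(e^{its}u)\|\le r$.
\end{proof}

\subsection{The boundary layer}
We measure the energy near the boundary by
\[
\cM=1+\frac1h\int_\Om\la\ds/h\ra^{-6}e\,dx .
\]
It is not yet known that $\cM$ is bounded, so errors will be recorded as $o(\cM)$. The next proposition is proved in Section~\ref{s.slab}.

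\begin{proposition}\label{p.double}
There are $R_1$ and $C$ such that, for large $n$,
\[
\cM\le C+\frac Ch\int_{\Om_{R_1h}}|u|^2dx .
\]
\end{proposition}

For small $\ell>0$, let $p$ run over a maximal $\ell$-separated subset of $\partial\Om$. Choose real functions $\zeta_p\in C_c^\infty(B(p,4\ell))$ with $|\nabla^j\zeta_p|\le C_j\ell^{-j}$ and $\sum_p\zeta_p^2=1$ on $\{|\ds|\le\ell\}$. The balls $B(p,5\ell)$ have bounded overlap. In each of them we use the coordinates
\[
x=p+hy-h\tau\nu(p),\qquad y\in\nu(p)^\perp,\quad\tau\in\R .
\]
As $\partial\Om$ is $C^{1,1}$,
\begin{equation}\label{flat}
|\ds/h-\tau|\le C\ell^2/h\qquad\text{in }B(p,5\ell).
\end{equation}

In this subsection $\ell=h^{2/3}$, so that $\ell^2/h=h/\ell=h^{1/3}$. Let $Y_p(\xi,\tau)$, $\xi\in\nu(p)^\perp$, be the unitary Fourier transform in $y$ of $h^{(d-1)/2}\zeta_pu$. We abbreviate
\[
\int_*=\sum_p\int_{\nu(p)^\perp}d\xi,\qquad\|Y\|_R^2=\int_*\int_{-R}^R|Y_p|^2d\tau .
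\]
For $R\ge1$, Plancherel's theorem and \eqref{flat} give
\begin{equation}\label{growth}
\|Y\|_R^2+\|\partial_\tau Y\|_R^2+\||\xi|Y\|_R^2\le CR^6\cM .
\end{equation}

Let $S(\xi,\tau)$ vanish for $\tau\le0$. For $\tau>0$, let it solve $S''+(1-|\xi|^2)S=0$ with $S(0)=0$ and $S'(0+)=1$. The role of the homogenized normal derivative is played by
\[
g_p(\xi)=\int_0^1Y_p\,S\,d\tau\Big/\int_0^1S^2d\tau .
\]
Note that $\int_*\one_{|\xi|\le2}|g|^2\le C\cM$ by \eqref{growth}.

\begin{lemma}\label{l.profile}
For all $R\ge1$ and $\sigma>0$,
\[
\big\|Y-\one_{|\xi|\le2}\,gS\big\|_R^2=o(\cM),\qquad\int_*\one_{1+\sigma\le|\xi|\le2}|g|^2=o(\cM).
\]
\end{lemma}

\begin{proof}
Fix $K\ge2$ and $\phi\in C_c^\infty(0,R)$. Apply \eqref{helm} to $\sum_p\zeta_p\,\phi(\tau)\Psi_p(y)$, where the $\Psi_p\in L^2$ are arbitrary functions with Fourier support in $\{|\xi|\le K\}$. By \eqref{flat}, this test function is supported in $\Om_{2Rh}$ for large $n$. Commuting $h^2\Delta$ with $\zeta_p$ costs a factor $h^{1/3}$. Duality and \eqref{basic} give
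\begin{equation}\label{ode}
\int_*\one_{|\xi|\le K}\Big|\int Y\big(\phi''+(1-|\xi|^2)\phi\big)d\tau\Big|^2\le C(\eta^2+h^{2/3})\cM+Ch=o(\cM).
\end{equation}
Also $Y=0$ for $\tau\le-Ch^{1/3}$. By Poincar\'e's inequality and \eqref{growth},
\begin{equation}\label{dir}
\|\one_{\tau<0}Y\|_R^2=o(\cM).
\end{equation}

Given $\sigma'>0$, there are finitely many $\phi_j\in C_c^\infty(0,R)$ and a constant $C$ such that
\[
\|v-g(v)S\|^2_{L^2(-R,R)}\le\sigma'\|v\|^2_{H^1(-R,R)}+C\|v\|^2_{L^2(-R,0)}+C\sum_j\Big|\int v\big(\phi_j''+(1-|\xi|^2)\phi_j\big)\Big|^2
\]
for all $v\in H^1(-R,R)$ and $|\xi|\le K$. Here $g(v)$ is defined as $g_p$ was. Indeed, otherwise take a dense sequence of test functions and counterexamples with left side equal to one. They are bounded in $H^1$, and a subsequence converges in $L^2$, with $|\xi|$ converging too. The limit is continuous, vanishes on $(-R,0)$, and solves the differential equation on $(0,R)$. It is thus a multiple of $S$, so the left side tends to zero, a contradiction.

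Apply this inequality to $v=Y_p(\xi,\cdot)$ and integrate. Since $\sigma'$ is arbitrary, \eqref{growth}--\eqref{dir} yield
\begin{equation}\label{approx}
\|\one_{|\xi|\le K}(Y-gS)\|_R^2=o(\cM)\qquad\text{for all }K\text{ and }R .
\end{equation}

For $1+\sigma\le|\xi|\le K$ we have $\int_0^RS^2\ge ce^{cR}$, with $c=c(\sigma,K)>0$. Hence \eqref{growth} and \eqref{approx} imply
\[
\limsup_{n\to\infty}\ \cM^{-1}\int_*\one_{1+\sigma\le|\xi|\le K}|g|^2\le CR^6e^{-cR}.
\]
Letting $R\to\infty$ shows that the left side is zero. This proves the second assertion. The first now follows from \eqref{approx} and the bound $\|\one_{|\xi|>K}Y\|_R^2\le CR^6K^{-2}\cM$.
\end{proof}

With $\kappa=(1-|\xi|^2)_+^{1/2}$, define a nonnegative measure $m=m_n(t)$ on $\partial\Om\times\overline{B_2}$ by
\[
\int a\,dm=\int_*\one_{|\xi|\le2}\,|g_p(\xi)|^2\ \frac12\int_{-1}^1a\big(p,\xi+b\kappa\,\nu(p)\big)\,db .
\]
It depends continuously on $t$, and its mass $|m|$ is at most $C\cM$.

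\begin{lemma}\label{l.bdry}
For Lipschitz $\varphi$ and $w=w_n\in\eta\Gamma$ with $|w|\le W$,
\[
\cB(\varphi,w)=\int\varphi(x)\,(w\cdot\nu(x))\,e^{iw\cdot\xi}\,dm(x,\xi)+o(\cM).
\]
\end{lemma}

\begin{proof}
We have $\nabla\theta_h=h^{-1}\theta'(\ds/h)\nabla\ds$. Apply Lemma~\ref{l.corr} to $u^w$ and to $\bar u$, with test functions $\varphi\,\theta'(\ds/h)\partial_i\ds$ multiplied by $\bar u$ and by $u^w$ respectively. This replaces $A^\eps$ by $I$ in $\cB$, with error $O(\eta\cM)$.

Next insert $\sum_p\zeta_p^2=1$, using
\[
\zeta_p^2(\bar u\nabla u^w-u^w\nabla\bar u)=\zeta_p\bar u\,\nabla(\zeta_pu^w)-\zeta_pu^w\,\nabla(\zeta_p\bar u).
\]
On each patch replace $\zeta_pu^w$, $\varphi$, $\nabla\ds$, $\ds/h$ by $(\zeta_pu)^w$, $\varphi(p)$, $-\nu(p)$, $\tau$. The total error is $O(h^{1/3}\cM)$. With $w_p=-w\cdot\nu(p)$, Plancherel's theorem gives
\[
\cB(\varphi,w)=\int_*\varphi(p)\,e^{iw\cdot\xi}\,Q_p(Y_p,Y_p)+o(\cM),
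\]
where
\[
Q_p(v_1,v_2)=\int\theta'(\tau)\Big(\overline{v_1(\tau)}\,v_2'(\tau+w_p)-\overline{v_1'(\tau)}\,v_2(\tau+w_p)\Big)d\tau .
\]
Integration by parts bounds both $|Q_p(v_1,v_2)|$ and $|Q_p(v_2,v_1)|$ by $C\|v_1\|_{H^1}\|v_2\|_{L^2}$, with norms taken on $(0,2W+2)$. By Lemma~\ref{l.profile} and \eqref{growth}, we may therefore replace $Y$ by $\one_{|\xi|\le2}gS$.

On the support of $\theta'$, both $\tau$ and $\tau+w_p$ are positive. The expression in parentheses in $Q_p(S,S)$ is then a constant Wronskian, and $\int\theta'=1$. For $|\xi|\le1$ this gives
\[
Q_p(S,S)=-\frac{\sin(\kappa w_p)}\kappa=(w\cdot\nu(p))\,\frac12\int_{-1}^1e^{ib\kappa\,w\cdot\nu(p)}\,db .
\]
For $1<|\xi|\le2$, the first and last members differ by $O(|\xi|-1)$. This contributes $o(\cM)$, by the second assertion of Lemma~\ref{l.profile}.
\end{proof}

\begin{corollary}\label{c.bound}
For large $n$ we have $\cM+|m|\le C$, where $C$ depends only on $A,\varrho,\Om,r$. In particular, $\int_{\Om_{Rh}}e\le C_Rh$.
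\end{corollary}

\begin{proof}
Since $\eta\to0$, we can choose $w^i\in\eta\Gamma$ with $w^i\to e_i/4$. Apply Lemmas~\ref{l.cons} and~\ref{l.bdry} with $\varphi=\nu_i$ and $w=w^i$, sum over $i$, and take real parts. On the support of $m$,
\[
\sum_i\nu_i\,(w^i\cdot\nu)\cos(w^i\cdot\xi)\ge\tfrac14\cos\tfrac12-o(1).
\]
Thus $|m|\le C+o(\cM)$. Lemma~\ref{l.profile} gives $h^{-1}\int_{\Om_{R_1h}}|u|^2\le C|m|+o(\cM)$. By Proposition~\ref{p.double}, $\cM\le C+o(\cM)$.
\end{proof}

\subsection{The transport equation and the proof of Theorem \ref{t.cluster}}
For smooth $\varphi$, let $F_n(t,\varphi,w)=\int\varphi\,u^w\bar u\,dx$. These functions are uniformly Lipschitz in $t$. They are uniformly bounded in $C^2$ as functions of $w$, since one derivative can be moved onto $\varphi\bar u$. By Lemma~\ref{l.corr}, inserting the weight $\varrho^\eps$ changes $F_n$ by $O(\eta)$.

A bounded sequence in $L^2$ with $h\nabla u$ bounded in $L^2$ has a semiclassical measure, and no mass is lost at $|\xi|=\infty$ \cite{Gerard,LP}. Hence, along a subsequence,
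\begin{equation}\label{wigner}
F_n(t,\varphi,w)\to\int\varphi(x)e^{iw\cdot\xi}d\mu_t(x,\xi)
\end{equation}
for all $t$, with convergence in $C^1_{\rm loc}$ with respect to $w$. Here $(\mu_t)_{t\in\R}$ is a weakly continuous family of probability measures on $\overline\Om\times\R^d$. By Corollary~\ref{c.bound}, we may also assume that $\frac12m_n(t)\,dt$ converges weakly to a measure $\fm\ge0$ on $\R\times\partial\Om\times\overline{B_2}$.

\begin{proposition}\label{p.transport}
Each $\mu_t$ is carried by $\overline\Om\times S^{d-1}$, and for all $a\in C_c^\infty(\R^{1+2d})$,
\begin{equation}\label{transport}
\int_\R\int(\partial_ta+\xi\cdot\nabla_xa)\,d\mu_t\,dt=\int\nu\cdot\nabla_\xi a\,d\fm .
\end{equation}
\end{proposition}

\begin{proof}
Use \eqref{helm} with $\phi=\varphi\,\theta_h\int\psi(w)\overline{u^w}\,dw$, where $\psi\in C_c^\infty(\R^d)$. By Corollary~\ref{c.bound},
\[
(h^2\Delta+1)\phi=\varphi\int(\Delta\psi+\psi)(w)\,\overline{u^w}\,dw+O(h^{1/2})\quad\text{in }L^2(\Om).
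\]
In the limit, $\int\varphi(x)(1-|\xi|^2)\hat\psi(\xi)\,d\mu_t=0$. This proves the first claim.

Now fix $w\in\R^d$ and choose $w_n\in\eta\Gamma$ tending to $w$. In the integral $\int\theta_h\nabla\varphi\cdot J^{w_n}$, we replace $A^\eps$ by $I$ using Lemma~\ref{l.corr}, remove $\theta_h$ using Corollary~\ref{c.bound}, and integrate by parts. The result is
\[
2\sum_j\partial_{w_j}F_n(t,\partial_j\varphi,w_n)+o(1)\longrightarrow2i\int\xi\cdot\nabla\varphi\;e^{iw\cdot\xi}\,d\mu_t .
\]
The weights $\theta_h$ and $\varrho^\eps$ can likewise be removed from the integral on the left of \eqref{cons}. For $a=\varphi(x)e^{iw\cdot\xi}$, Lemma~\ref{l.bdry} says that
\[
\frac1{2i}\cB(\varphi,w_n)=-\frac12\int\nu\cdot\nabla_\xi a\,dm_n(t)+o(1).
\]
Multiplying \eqref{cons} by a test function $k(t)$ and passing to the limit proves \eqref{transport} for $k(t)\varphi(x)e^{iw\cdot\xi}$. All the measures are compactly supported in $(x,\xi)$, so the general case follows by linearity and density.
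\end{proof}

Theorem~\ref{t.cluster} now follows from \eqref{wigner}, Proposition~\ref{p.transport} and Lemma~\ref{l.super}. \qed

\subsection{Proof of Theorem \ref{t.QE}}
We may take $a$ real with mean zero. By the min-max principle, $\dim\mathcal A_\eps^N\simeq N^{d/2}$ for large $N$, uniformly in $\eps$. Suppose the theorem fails. After changing the sign of $a$ if needed, there are $c>0$, sequences with $N_n\to\infty$ and $\eps_n^2N_n\to0$, and index sets $I_n$ such that
\[
\#I_n\ge cN_n^{d/2},\qquad cN_n\le\lambda_{\eps_n,k}\le N_n,\qquad\int a|\psi_{\eps_n,k}|^2\varrho^{\eps_n}\ge c\quad(k\in I_n).
\]
Let $h=N_n^{-1/2}$, and let $G_{x,\xi}$ be the normalized Gaussian coherent states at scale $h$. The Husimi measures
\[
\mu_{n,k}=(2\pi h)^{-d}\Big|\int\psi_{\eps_n,k}\overline{G_{x,\xi}}\Big|^2dx\,d\xi
\]
are tight and converge to the corresponding semiclassical measures \cite{LP}. Bessel's inequality in $L^2(\varrho^{\eps_n}dx)$ shows that their average $\bar\mu_n$ over $k\in I_n$ satisfies $\bar\mu_n\le C\,dx\,d\xi$.

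For a measure $\mu$, let $\mu^\flat$ be its image under $\xi\mapsto\xi/|\xi|$. Let $\mathcal K$ be the set of probability measures $\mu$ on $\overline\Om\times\{\sqrt c\le|\xi|\le1\}$ with the following two properties:
\begin{itemize}
\item $\int a\,d\mu\ge c$;
\item $\mu_t\equiv\mu^\flat$ solves \eqref{transport} with $\fm=dt\otimes m$, for some $m\ge0$ on $\partial\Om\times\overline{B_2}$ whose mass is at most the constant of Corollary~\ref{c.bound} for $r=1$.
\end{itemize}
This set is convex and weakly compact. For an eigenfunction, the measures $\mu_t$ and $m_n(t)$ above do not depend on $t$. So Proposition~\ref{p.transport}, after a dilation in $\xi$, shows that every limit point of every sequence $\mu_{n,k_n}$ with $k_n\in I_n$ lies in $\mathcal K$. By Hahn--Banach separation, any limit point $\mu$ of $\bar\mu_n$ lies in $\mathcal K$ too. Moreover, $\mu^\flat$ is absolutely continuous.

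Lemma~\ref{l.super} gives a random ray such that $(\gamma(t),\dot\gamma(t+))$ has law $\mu^\flat$ for almost every $t$, and hence for every $t\in[0,T)$ by right continuity. A ray is straight inside $\Om$. At a transversal contact, \eqref{ray} and the constraint $\gamma\subset\overline\Om$ force specular reflection. Thus almost every one of these rays is the billiard orbit of its initial point. It follows that $\mu^\flat$ is invariant, and by ergodicity it is the Liouville measure. Then $\int a\,d\mu=0$, contrary to $\mu\in\mathcal K$. \qed

\section{A slab estimate for periodic Helmholtz operators}\label{s.slab}

Here we work in $\R^d$ at the scale of the wavelength. Let
\[
\mathsf H=-\diver(A^\eta\nabla)-\varrho^\eta .
\]
The coefficients may be replaced by any translate of themselves, with no effect on the constants.

\begin{theorem}\label{t.slab}
There are $\eta_0,R_0,C>0$ such that the following holds. For $\eta\le\eta_0$, any unit vector $\mathbf n$ and any $U\in H^1(\R^d)$, with $\tau=\mathbf n\cdot y$,
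\[
\|\la\tau\ra^{-3}U\|_{L^2}+\|\la\tau\ra^{-3}\nabla U\|_{L^2}\le C\|U\|_{L^2(|\tau|\le R_0)}+C\|\mathsf HU\|_{H^{-1}} .
\]
\end{theorem}

We use a standard fact from Bloch theory \cite{CV,BS}. For small $k\in\R^d$, the periodic operator $-\varrho^{-1}(\nabla+ik)\cdot A(\nabla+ik)$ has a simple lowest eigenvalue $E(k)$, and the rest of its spectrum is bounded below by a positive constant. The function $E$ is real analytic, and with our normalization $E(k)=|k|^2+O(|k|^3)$. Consequently $E_\eta(\xi)=\eta^{-2}E(\eta\xi)$ tends to $|\xi|^2$ in $C^2$ on bounded sets.

\begin{proof}
Write $\|U\|_\sharp=\|\la\tau\ra^{-3}U\|_{L^2}$ and $\mathcal F=\|\mathsf HU\|_{H^{-1}}$. Translation by $w$ increases $\|\cdot\|_\sharp$ by at most a factor $C\la w\ra^3$.

\emph{Step 1: removal of high frequencies.} Testing $\mathsf HU$ with $\la\tau\ra^{-6}\overline U$ gives
\[
\|\nabla U\|_\sharp\le C(\|U\|_\sharp+\mathcal F).
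\]
Take $\beta\in C_c^\infty(B_1)$ with $0\le\beta\le1$ and $\beta(0)=1$, and define $\hat V(\xi)=\beta(\xi/K)\hat U(\xi)$. Writing $V$ as a convolution, we get $\|U-V\|_\sharp\le CK^{-1}\|\nabla U\|_\sharp$. Fix $K\ge2$ so large that these two bounds imply
\begin{equation}\label{s1}
\|U\|_\sharp+\|\nabla U\|_\sharp\le C\|V\|_\sharp+C\mathcal F .
\end{equation}

\emph{Step 2: the Bloch symbol.} Let $\mathsf L=-(\varrho^\eta)^{-1}\diver(A^\eta\nabla)$ on $L^2(\R^d;\varrho^\eta dy)$. By \eqref{ell}, $\mathcal F$ is comparable to $\|(\mathsf L+1)^{-1/2}(\mathsf L-1)U\|$. Let $U_\xi$ be the Floquet transform of $U$. It is an $\eta\Gamma$-periodic function whose cell average is $\hat U(\xi)$.

For $|\xi|\le K$ and small $\eta$, each eigenvalue $\lambda$ of the fiber of $\mathsf L$ at $\xi$ is either $E_\eta(\xi)$ or at least $c\eta^{-2}$. In both cases $|\lambda-1|(\lambda+1)^{-1/2}\ge c|E_\eta(\xi)-1|$. The Floquet--Plancherel identity yields
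\begin{equation}\label{s2}
\int|E_\eta(\xi)-1|^2|\hat V(\xi)|^2d\xi\le C\mathcal F^2 .
\end{equation}

\emph{Step 3: convexity.} Fix $\xi'\in\mathbf n^\perp$ with $|\xi'|\le K$, and put $q(\lambda)=E_\eta(\xi'+\lambda\mathbf n)-1$ for $|\lambda|\le2K$. For small $\eta$ we have $q''\ge1$ and $q(\pm2K)>0$. There are then \emph{real} numbers $a_\pm\in[-2K,2K]$ such that
\begin{equation}\label{roots}
|q(\lambda)|\ge\tfrac12|\lambda-a_+||\lambda-a_-| .
\end{equation}
Indeed, if $q$ changes sign, take its two zeros. Otherwise let both $a_\pm$ be the point where $q$ is minimal.

Let $v(\tau)$ be the Fourier transform of $V$ in the variables of $\mathbf n^\perp$, evaluated at $\xi'$. Put $G=(-i\partial_\tau-a_+)(-i\partial_\tau-a_-)v$. By \eqref{roots}, $\|G\|_{L^2(\R)}\le2\|q\hat v\|_{L^2(\R)}$. Since $a_\pm$ are real, integrating the two first-order factors in turn gives
\[
|v(\tau)|\le C\la\tau\ra^{3/2}\big(|v(0)|+|v'(0)|+\|G\|_{L^2}\big)\le C\la\tau\ra^{3/2}\big(\|v\|_{L^2(-1,1)}+\|G\|_{L^2}\big).
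\]
The last step is the local $H^2$ estimate for an ordinary differential equation with bounded coefficients. Integrating in $\tau$ and $\xi'$ and using \eqref{s2}, we obtain
\begin{equation}\label{s3}
\|V\|_\sharp\le C\|V\|_{L^2(|\tau|\le1)}+C\mathcal F .
\end{equation}

\emph{Step 4: absorption.} The function $V$ is the convolution of $U$ with a fixed Schwartz kernel. Hence
\[
\|V\|_{L^2(|\tau|\le1)}\le C\|U\|_{L^2(|\tau|\le R_0)}+CR_0^{-1}\|U\|_\sharp .
\]
Combine this with \eqref{s1} and \eqref{s3}, and choose $R_0$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.double}]
We now use the patches $\zeta_p$ with $\ell=h^{1/2}$, so the right side of \eqref{flat} is bounded. Take $W=1$ in the definition of $\theta_h$ and set $\zeta=\zeta_p\theta_h$. Apply Theorem~\ref{t.slab} to $U(y)=(\zeta u)(p+hy)$ with $\mathbf n=-\nu(p)$. Since $\zeta$ is supported inside $\Om$, the product rule gives
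\[
h^d\|\mathsf HU\|_{H^{-1}}^2\le C\int\big(|\zeta f|^2+|h\nabla\zeta|^2e\big)dx .
\]
On $B(p,4\ell)$ we have $|h\nabla\zeta|^2\le Ch+C\one_{\Om_{3h}}$. Sum over $p$, and use \eqref{basic}, \eqref{flat} and $\sum_p\zeta_p^2=1$. For some $R_2\ge3$ this gives
\[
\int_{\{3h\le\ds\le h^{1/2}\}}\la\ds/h\ra^{-6}e\le C\int_{\Om_{R_2h}}e+Ch .
\]
Where $\ds\ge h^{1/2}$, the weight is at most $h^3$. Finally, Caccioppoli's inequality bounds $\int_{\Om_{R_2h}}e$ by $C\int_{\Om_{2R_2h}}|u|^2+C\|f\|_{L^2}^2$. The proposition follows with $R_1=2R_2$.
\end{proof}

\appendix

\section{Lemmas on rays}

For $X\in C([0,T];\R^d)$ and $\Xi\in BV((0,T);\R^d)$, put
\[
\mathcal I(X,\Xi)=\int_{(0,T)}\big(|D\Xi|+\nu(X)\cdot D\Xi\big).
\]
The integrand is a nonnegative measure. Since $|\nu|<1$ off $\partial\Om$, a curve $\gamma$ in $\overline\Om$ with $\dot\gamma\in BV$ and $|\dot\gamma|=1$ a.e.\ is a ray exactly when $\mathcal I(\gamma,\dot\gamma)=0$.

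On sets where the variation of $\Xi$ is bounded, $\mathcal I$ is lower semicontinuous in $C\times L^1$. To see this, insert a cutoff $k\in C_c(0,T)$ with $0\le k\le1$. The first term is then lower semicontinuous and the second is continuous, and $\mathcal I$ is the supremum over $k$.

\begin{lemma}\label{l.compact}
The set $\cR_T$ is compact in $C([0,T];\R^d)$.
\end{lemma}

\begin{proof}
The variation of $\dot\gamma$ equals $-\int\nu(\gamma)\cdot D\dot\gamma$. Integration by parts bounds this by $2+CT$. So any sequence of rays has a subsequence that converges uniformly, with velocities converging in $L^1$. The limit has unit speed and $\mathcal I=0$.
\end{proof}

\begin{lemma}\label{l.super}
Let $(\mu_t)_{t\in\R}$ be a weakly continuous family of probability measures on $\overline\Om\times S^{d-1}$. Suppose it satisfies \eqref{transport} with a Radon measure $\fm\ge0$ on $\R\times\partial\Om\times\overline{B_2}$. Then there is a probability measure $\Pi$ on $\cR_T$ such that
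\[
\int_0^T\!\!\int a\,d\mu_t\,dt=\int_{\cR_T}\int_0^Ta(t,\gamma(t),\dot\gamma(t))\,dt\,d\Pi(\gamma)
\]
for all bounded continuous $a$.
\end{lemma}

\begin{proof}
Let $\mu=dt\,\mu_t$. Let $k_\sigma\geq0$ be a mollifier in $(t,x,\xi)$ supported in a ball of radius $\sigma$, and let $G$ be a fixed Gaussian probability density in $(x,\xi)$. Put $\mu^\sigma=k_\sigma*\mu+\sigma G$. By \eqref{transport}, $\mu^\sigma$ solves the continuity equation for the vector field
\[
\frac1{\mu^\sigma}\big(k_\sigma*(\xi\mu),\,-k_\sigma*(\nu\fm)\big).
\]
This field is smooth and compactly supported in $(x,\xi)$. Let $(X,\Xi)$ be its trajectory on $[0,T]$, started with law $\mu^\sigma_0/(1+\sigma)$. The law at time $t$ is then $\mu_t^\sigma/(1+\sigma)$. We have $|\dot X|\le1$, and
\[
\mathbb E\int_0^T|\dot\Xi|\le C,\qquad\mathbb E\int_0^T|\dot X-\Xi|\le C\sigma,\qquad\mathbb E\,\mathcal I(X,\Xi)\le C\sigma .
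\]
The last bound holds because $1-\nu(x)\cdot\nu(x')\le C\sigma$ when $x'\in\partial\Om$ and $|x-x'|\le\sigma$.

The laws of $(X,\Xi)$ are therefore tight in $C\times L^1$. Take a limit as $\sigma\to0$. Its time-integrated marginal is $\mu$, so almost surely $X\in\overline\Om$ and $|\Xi|=1$ a.e. The second bound gives $\dot X=\Xi$. For $M,b>0$, the set $\{|D\Xi|(0,T)\le M,\ \mathcal I\le b\}$ is closed, so it has limit probability at least $1-C/M$. Letting $b\to0$ and then $M\to\infty$ shows that $X$ is almost surely a ray.
\end{proof}

The last lemma is needed only to compare \eqref{GCC} with the condition in \cite{BLR}.

\begin{lemma}\label{l.MS}
If $\partial\Om$ is smooth, every ray is a generalized geodesic in the sense of \cite[Definition 24.3.7]{Hormander}.
\end{lemma}

\begin{proof}
Near a contact time $t_0$, put $b=\ds(\gamma)$, $p=\dot b$, $v=\dot\gamma-p\nabla\ds$ and $q=\nabla^2\ds\,v\cdot v$. Using \eqref{ray} and $\nabla^2\ds\,\nabla\ds=0$, we find
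\[
Dp=q\,dt+\alpha,\qquad\dot v=-q\nabla\ds-p\nabla^2\ds\,v .
\]
Thus $v$, $q$ and $p^2=1-|v|^2$ are Lipschitz, and $(p^2-2bq)'=-2bq'$. There are three cases.

If $p^2(t_0)>0$, then $p$ changes sign by a jump of definite size at each nearby contact. Since $\alpha$ is finite, $t_0$ is an isolated specular reflection.

If $p(t_0)=0$ and $q(t_0)>0$, then $b$ is strictly convex near $t_0$. So $t_0$ is the only contact and carries no atom, and the ray is straight.

If $p(t_0)=0$ and $q(t_0)\le0$, then $p(t)^2\le C|t-t_0|\max b\le C|t-t_0|^2\max|p|$, with maxima taken between $t_0$ and $t$. Hence $p=O(|t-t_0|^2)$ and $\ddot\gamma(t_0)=-q\nabla\ds$, which is the acceleration of a geodesic of $\partial\Om$.

These are the hyperbolic, diffractive and gliding cases of the definition.
\end{proof}

\end{document}
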